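\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{reminder}[theorem]{Reminder}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\RP}{{\mathbb{RP}}}
\renewcommand{\SS}{{\mathbb S}}
\newcommand{\co}{\colon\thinspace}
\newcommand{\aquot}[1]{\mathbin{/\!/_{\!#1}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gl}{\mathrm{gl}}
\DeclareMathOperator{\Free}{Free}
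\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}

\title{$\E_n$-quotients and Moore spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We determine, for every prime $p$ and all $n$ and $k$, whether the Moore spectrum $\SS/p^k$ is a unital retract of an $\E_n$-ring of characteristic $p^k$. This happens exactly when $n(p-1)$ is smaller than the stem of the Mahowald invariant of $p^k$. In that range, the free $\E_n$-ring with $p^k=0$ is the smash product of $\SS/p^k$ with a suspension spectrum. Moreover, in any $p$-local commutative ring spectrum, the cofiber of a degree zero multiple of $p^k$ splits off the corresponding $\E_n$-quotient.

  As applications, we show that the $\E_{n+1}$-power operations on $p^k$ are trivial in every arity in this range, and we construct $\E_{2k-4}$-rings of characteristic $2^k$ with the Bousfield class of the Moore spectrum. We also find the exact order of the stabilization map from the universal cover of $\Omega^nS^{n+1}$ to $QS^1$.
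\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Setting an element $x$ of a commutative ring equal to zero kills the multiples of $x$ and nothing else. For a commutative ring spectrum $R$, the outcome depends on how much structure the quotient is required to have. The cofiber $R/x$ loses only the multiples of $x$, but it need not be a ring. The universal $\E_n$-algebra $R \aquot{n} x$ with a nullhomotopy of $x$ is a ring by construction, but it can lose much more. The theorem of Hopkins and Mahowald identifies $\SS \aquot{2} p$ with $H\F_p$, so in that case a single relation destroys all of the positive stable stems.

Hill and Lawson \cite{HillLawson} explained where such extra relations come from. They expressed $R \aquot{n} x$ as a relative tensor product over a free $\E_{n+1}$-algebra, and deduced that every $\E_{n+1}$-operation on $x$ dies along with $x$. In this paper we ask when there are no extra relations at all, and we answer the question for powers of a prime.

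Define $r_p(k) = 2k$ if $p$ is odd, and
\begin{equation}\label{eq:r}
  r_2(k) =
  \begin{cases}
    2k-1 & k \equiv 0,1 \pmod 4,\\
    2k-2 & k \equiv 2 \pmod 4,\\
    2k-3 & k \equiv 3 \pmod 4.
  \end{cases}
\end{equation}
The Mahowald invariant of $2^k$ lies in stem $r_2(k)$, and for odd $p$ that of $p^k$ lies in stem $(p-1)r_p(k)-1$ \cite{MahowaldRavenel}. Write $W_n$ for the universal cover of $\Omega^nS^{n+1}$, and $\zeta_n\co W_n \to QS^1$ for the stabilization map.

\begin{theorem*}[\ref{thm:main}]
  For a prime $p$ and integers $n,k \geq 1$, the following are equivalent.
  \begin{enumerate}
  \item $n < r_p(k)$.
  \item The class $p^{k-1}\zeta_n$ is zero in the $p$-local stable cohomotopy of $W_n$.
  \item There is an equivalence of spectra under $\SS/p^k$
    \[
      \SS \aquot{n} p^k \simeq \SS/p^k \wedge (W_n)_+.
    \]
  \item For every $p$-local $\E_\infty$-ring $R$ and every $x \in p^k\pi_0R$, the map $R/x \to R \aquot{n} x$ has an $R$-linear retraction.
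  \item There is an $\E_n$-ring $A$ whose unit extends to a split monomorphism of spectra $\SS/p^k \to A$.
  \end{enumerate}
\end{theorem*}

\begin{remark}
  Our motivation is the problem of finding the largest $n$ for which $\SS/p^k$ is itself an $\E_n$-ring. Burklund \cite{Burklund} constructed such structures when $k \geq n+1$ for odd $p$, and when $k \geq \frac32(n+1)$ for $p=2$. We do not solve that problem. Our theorem solves its analogue for retracts, which gives an upper bound, and it produces no new multiplications on Moore spectra. The two problems are different: for odd $p$ the spectrum $\SS/p$ satisfies (5) with $n=1$, and it is not an $\E_1$-ring.
\end{remark}

\subsection{Roots of units}

The closest earlier work is due to Hahn \cite{Hahn}. At odd primes, he applied the Cohen--Moore--Neisendorfer theorem to the Thom spectrum description of $\SS \aquot{n} p^k$. He showed that the reduction $\SS/p^k \to \SS/p$ factors through $\SS \aquot{2k-2} p^k$, that there are nonzero $K(h)$-local $\E_{2k-1}$-rings with $p^k=0$ at every height $h$, and that this last bound is sharp at height one. The idea of putting an exponent theorem into this Thom spectrum is his, and our proof of (3) at odd primes is a refinement of his argument. Most of what is new here concerns the prime $2$ and the universal statement (4).

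When $u = 1-x$ is a unit, $R \aquot{n} x$ is a Thom spectrum over $\Omega^nS^{n+1} \simeq S^1 \times W_n$. The circle contributes $R/x$, and the twist over $W_n$ is the image of $\zeta_n$ under an infinite loop map determined by $u$. This twist vanishes if $\zeta_n$ is killed by an integer $e$ and $u$ is an $e$th power. We therefore need an exponent and a root.

At the prime $2$ the Cohen--Moore--Neisendorfer theorem is not available. However, we only need the order of a \emph{stable} class. The Kahn--Priddy theorem is a classical way to bound such orders \cite{KahnPriddy, Segal}, and Kuhn's delooped form of it \cite{Kuhn} gives the sharp bound.

The root does not exist in general: already $1-2^k$ fails to be a $2^{k-1}$th power in $\Z_2$ for $k \geq 2$. We adjoin it in two ways. For the sphere we pass to an unramified extension. For a general ring we pass to a completion of the free $\E_\infty$-ring on a class $y$, where $1-p^ky$ has the required root, and then extract the homogeneous part of the resulting retraction.

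Finally, the result of Hill and Lawson turns a power operation of arity $p$ into an obstruction, and this shows that the range cannot be extended.

\subsection{Applications to stable homotopy}

The operation of arity $p$ turns out to be the only one that matters. Write $B_m(\R^d)$ for the space of unordered configurations of $m$ points in $\R^d$.

\begin{corollary*}[\ref{cor:operations}]
  If $n < r_p(k)$, then for every $m$ the total power operation $P_m(p^k)$ restricts to the constant $p^{km}$ in the $p$-local stable cohomotopy of $B_m(\R^{n+1})$.
\end{corollary*}

We also obtain a $2$-primary counterpart of Hahn's examples. They contrast with the theorem of Mathew, Naumann and Noel \cite{MNN} that $H\Z$ detects nilpotence in $\E_\infty$-rings.

\begin{corollary*}[\ref{cor:bousfield}]
  If $n < r_2(k)$, and in particular if $n \leq 2k-4$, there is an $\E_n$-ring of characteristic $2^k$ with the Bousfield class of $\SS/2$.
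\end{corollary*}

For comparison, Burklund's structures give such a ring for $n \leq \frac23 k - 1$.

\section{Quotients and Thom spectra}\label{sec:thom}

Throughout, $p$ is a prime and $n,k \geq 1$. Spectra and stable cohomotopy groups are localized at $p$.

\begin{definition}
  Let $R$ be an $\E_\infty$-ring and $x \in \pi_0R$. The quotient $R \aquot{n} x$ is the $\E_n$-algebra in $R$-modules freely generated by the $\E_0$-algebra $R \to R/x$.
\end{definition}

This construction commutes with base change along maps of $\E_\infty$-rings.

A unit $u \in \pi_0R$ determines a map of spectra from the integral sphere to $\gl_1R$, and hence an infinite loop map $u_*\co QS^1 \to B\GL_1R$. For a class $z \in [X,QS^1]$, the element $u_*z$ is multiplicative in $u$ and additive in $z$. In particular,
\begin{equation}\label{eq:bilinear}
  (v^e)_*z = v_*(ez).
\end{equation}

\begin{reminder}\label{rem:thom}
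  Antol\'in-Camarena and Barthel \cite[\S 4]{ACB}, extending work of Szymik \cite{Szymik}, identify $R \aquot{n} (1-u)$ with the Thom spectrum of the $n$-fold loop map
  \[
    \Omega^nS^{n+1} \to QS^1 \xrightarrow{u_*} B\GL_1R.
  \]
  The inclusion $S^1 \to \Omega^nS^{n+1}$ induces the canonical map from $R/(1-u)$.
\end{reminder}

Since $W_n$ is simply connected, pointed maps from $W_n$ to $QS^1$ lift uniquely to the universal cover $\Omega^\infty \tau_{\geq 2}\Sigma^\infty S^1$. The same is true after localizing at $p$.

\begin{lemma}\label{lem:root}
  Suppose that $e\zeta_n = 0$ $p$-locally. If $R$ is a $p$-local $\E_\infty$-ring and $u \in \pi_0R$ is the $e$th power of a unit, then $u_*\zeta_n\co W_n \to B\GL_1R$ is null.
\end{lemma}

\begin{proof}
  Write $u = v^e$. On universal covers, $v_*$ is induced by a map of spectra $\tau_{\geq 2}\Sigma^\infty S^1 \to \tau_{\geq 2}\Sigma\gl_1R$. The target is $p$-local, so this map factors through the $p$-localization of its source. Hence $v_*(e\zeta_n) = 0$, and we conclude by \eqref{eq:bilinear}.
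\end{proof}

\begin{proposition}\label{prop:thomsplit}
  If $u_*\zeta_n$ is null, then there is an equivalence
  \[
    R \aquot{n} (1-u) \simeq R/(1-u) \wedge (W_n)_+
  \]
  of $R$-modules under $R/(1-u)$. In particular, $R/(1-u)$ is a retract of $R \aquot{n} (1-u)$.
\end{proposition}

\begin{proof}
  Loop multiplication gives a map $S^1 \times W_n \to \Omega^nS^{n+1}$ which is an isomorphism on homotopy groups. The classifying map of Reminder~\ref{rem:thom} is an $H$-map, so it pulls back to the external sum of its restrictions to $S^1$ and to $W_n$. The Thom spectrum is therefore the tensor product of $R/(1-u)$ with the Thom spectrum of $u_*\zeta_n$, and the latter is $R \wedge (W_n)_+$. Collapsing $W_n$ to a point gives the retraction.
\end{proof}

\section{Exponents}\label{sec:exponents}

In this section we bound the order of $\zeta_n$. The function $r_2$ enters as the edge of the Adams spectral sequence.

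\begin{reminder}\label{rem:adams}
  Let $\mathcal A$ be the mod $p$ Steenrod algebra and $s \geq 1$. The group $\Ext_{\mathcal A}^{s,t}(\F_p,\F_p)$ vanishes for $0 < t-s < r_2(s)$ when $p=2$, and for $0 < t-s < (2p-2)s-2$ when $p$ is odd. See \cite{Adams} and \cite[Theorem~3.4.5]{Ravenel}. Note that $r_2$ is strictly increasing.
\end{reminder}

\begin{lemma}\label{lem:cohomotopy}
  Let $B$ be a finite spectrum with cells in dimensions $1$ through $m$.
  \begin{enumerate}
  \item If $p=2$ and $m < r_2(k)$, then $2^{k-1}[B,\SS] = 0$.
  \item If $p$ is arbitrary and $m \leq (p-1)r_p(k)$, then $p^k[B,\SS] = 0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The group $[B,\SS]$ is a finite $p$-group, and it is computed by the Adams spectral sequence. Filtering $H^*(B;\F_p)$ by degree shows that the relevant part of the $E_2$-term in filtration $s$ is built from subquotients of sums of the groups $\Ext_{\mathcal A}^{s,s+j}(\F_p,\F_p)$ with $1 \leq j \leq m$. These vanish for $s=0$. By Reminder~\ref{rem:adams} they also vanish for $s \geq k$ in the first case, and for $s \geq k+1$ in the second. The result follows because multiplication by $p$ raises Adams filtration.
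\end{proof}

\begin{reminder}\label{rem:kuhn}
  Let $D_2X$ be the quadratic extended power of a connected pointed space $X$. The James--Hopf map $j\co QX \to QD_2X$ is natural in $X$. Its restriction to $\Omega^n\Sigma^nX$ factors through $QD_{n,2}X$, where $D_{n,2}X = S^{n-1}_+ \wedge_{\Sigma_2} X^{\wedge 2}$ \cite{CMT}. We have $D_{n,2}S^1 \simeq \Sigma\RP^n$.

  The delooped Kahn--Priddy theorem states that there is a $2$-local stable map $d\co D_2S^1 \to S^1$ for which the composite
  \[
    f\co QS^1 \xrightarrow{j} QD_2S^1 \xrightarrow{\Omega^\infty d} QS^1
  \]
  induces a $2$-local equivalence on universal covers. This is the first stage of Kuhn's theorem \cite{Kuhn}; see also \cite[\S 1]{Behrens}.
\end{reminder}

\begin{theorem}\label{thm:exponent}
  If $n < r_p(k)$, then $p^{k-1}\zeta_n = 0$.
\end{theorem}

\begin{proof}
  Suppose first that $p=2$. There is nothing to prove for $k=1$. If $k=2$ then $n=1$, and $\zeta_1\co \Omega S^3 \to QS^1$ is obtained by looping $\eta\co S^3 \to QS^2$. It is therefore killed by $2$.

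  Now let $k \geq 3$ and $e = 2^{k-1}$. Multiplication by $e$ on $QS^1$ is induced by the degree $e$ map $[e]$ of $S^1$. By naturality of $j$,
  \[
    f \circ (e\zeta_n) \simeq \Omega^\infty\bigl(d \circ D_2[e]\bigr) \circ j \circ \zeta_n.
  \]
  Let $\pi\co S^1 \wedge S^1 \to D_2S^1$ be the quotient map and $\tr$ its transfer. The formula for the extended power of a sum \cite[\S II.1]{BMMS} gives the stable identity
  \[
    D_2[e] = e + \binom{e}{2}\, \pi \circ \tr.
  \]
  The class $d \circ \pi$ lies in $\pi_1\SS \cong \Z/2$, and $\binom e2$ is even because $4$ divides $e$. Thus $d \circ D_2[e] = ed$.

  The map $j \circ \zeta_n$ factors through $Q\Sigma\RP^n$, and the restriction of $ed$ to $\Sigma\RP^n$ is null by Lemma~\ref{lem:cohomotopy}(1). Hence $f \circ (e\zeta_n)$ is null. Since $W_n$ is simply connected and $f$ is an equivalence on universal covers, $e\zeta_n = 0$.

  Suppose now that $p$ is odd, and put $m = k-1$. Because $\zeta_n$ factors through $\zeta_{n+1}$, it suffices to treat $n = 2m+1$. Serre's $p$-local equivalence
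  \[
    S^{2m+1} \times \Omega S^{4m+3} \to \Omega S^{2m+2}
  \]
  is the product of the suspension map with the looped Whitehead square. It gives
  \[
    W_{2m+1} \simeq W_{2m} \times \Omega^{2m+1}S^{4m+3},
  \]
  where $W_0$ is a point. The Whitehead square is stably null, so $\zeta_{2m+1}$ is pulled back from $\zeta_{2m}$. This finishes the case $m=0$.

  For $m \geq 1$, the theorem of Cohen, Moore and Neisendorfer \cite{CMN, Neisendorfer} says that the $p^m$th power map of $\Omega^{2m}S^{2m+1}$ factors $p$-locally through $S^1$. Its restriction to the simply connected space $W_{2m}$ is therefore null. Stabilization is an $H$-map, so $p^m\zeta_{2m} = 0$.
\end{proof}

\section{Adjoining roots}\label{sec:roots}

We now convert an exponent for $\zeta_n$ into splittings, beginning with the sphere.

\begin{proposition}\label{prop:sphere}
  If $p^{k-1}\zeta_n = 0$, then $\SS \aquot{n} p^k \simeq \SS/p^k \wedge (W_n)_+$ under $\SS/p^k$.
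\end{proposition}

\begin{proof}
  Both spectra are rationally trivial, so they are unchanged by base change to the $p$-complete sphere $\SS_p$. By Proposition~\ref{prop:thomsplit}, it suffices to show that the local system $\mathcal L$ of $\SS_p$-modules on $W_n$ classified by $u_*\zeta_n$ is trivial, where $u = 1-p^k$.

  If $p$ is odd or $k=1$, then $u$ is a $p^{k-1}$th power in $\Z_p^\times$, and Lemma~\ref{lem:root} applies.

  If $p=2$ and $k \geq 2$, then $u = (1+4a)^{2^{k-2}}$ for some $a \in \Z_2$. Let $R$ be the \'etale $\E_\infty$-algebra over $\SS_2$ whose $\pi_0$ is the ring of Witt vectors of $\F_4$ \cite[\S 7.5]{LurieHA}. The equation $b^2+b = a$ has a simple root in $\F_4$, and so it has a root in $\pi_0R$. Then $u = (1+2b)^{2^{k-1}}$, and Lemma~\ref{lem:root} gives a pointed trivialization of $\mathcal L \otimes_{\SS_2} R$. The module $R$ is free over $\SS_2$ on a basis containing $1$, so the unit has a retraction $R \to \SS_2$. The composite
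  \[
    \mathcal L \to \mathcal L \otimes_{\SS_2} R \simeq \underline{R} \to \underline{\SS}_2
  \]
  is an equivalence at the basepoint. Since $W_n$ is connected, it trivializes $\mathcal L$.
\end{proof}

For a general ring, $1-x$ need not even be invertible, and we work in the universal example.

\begin{reminder}
  Let $F$ be the free $p$-local $\E_\infty$-ring on a class $y$ of degree zero. It is graded, with $y$ in weight $1$ and $F_m = \Sigma^\infty_+B\Sigma_m$. Summing over the weights gives a symmetric monoidal, colimit-preserving functor $U$ from $\Z$-graded $F$-modules to $F$-modules. We write $M(s)$ for the shift of $M$ by $s$ in weight.

  If $M$ is concentrated in nonnegative weights, let $M_{\leq j}$ be its quotient by the weights greater than $j$, and put
  \[
    \widehat M = \lim_j U(M_{\leq j}) \simeq \prod_m M_m.
  \]
  This is an exact functor of $M$. The completion $\widehat F$ is an $\E_\infty$-algebra over $F$, with $\pi_0\widehat F = \Z_{(p)}[\![y]\!]$.
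\end{reminder}

\begin{lemma}\label{lem:homogeneous}
  Let $i\co M \to M'$ be a map of graded $F$-modules concentrated in nonnegative weights. If the canonical map $UM \to \widehat M$ extends to an $F$-linear map $UM' \to \widehat M$, then $i$ has a retraction.
\end{lemma}

\begin{proof}
  The right adjoint $G$ of $U$ places a copy of a module in every weight. There is a natural equivalence $GU(P) \simeq \bigoplus_{s \in \Z} P(s)$, under which the unit of the adjunction is the inclusion of the summand $s=0$. Projection to this summand is a natural retraction $GU(P) \to P$. Since $G$ preserves limits, we obtain a map
  \[
    G\widehat M \simeq \lim_j GU(M_{\leq j}) \to \lim_j M_{\leq j} \simeq M
  \]
  whose composite with the canonical map $M \to G\widehat M$ is the identity. Composing it with the adjoint $M' \to G\widehat M$ of the given extension produces a retraction of $i$.
\end{proof}

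\begin{proposition}\label{prop:universal}
  Suppose that $p^{k-1}\zeta_n = 0$. Then for every $p$-local $\E_\infty$-ring $R$ and every $x \in p^k\pi_0R$, the map $R/x \to R \aquot{n} x$ has an $R$-linear retraction.
\end{proposition}

\begin{proof}
  By base change, we may assume that $R = F$ and $x = p^ky$. Since $x$ is homogeneous, the map $F/x \to F \aquot{n} x$ underlies a map of graded $F$-modules in nonnegative weights.

  Let $e = p^{k-1}$. The coefficient of $y^m$ in the binomial series $(1-p^ky)^{1/e}$ is
  \[
    \frac{(-p)^m}{m!} \prod_{i=0}^{m-1} (1-ie),
  \]
  which lies in $\Z_{(p)}$. Hence $1-x$ is the $e$th power of a unit in $\pi_0\widehat F$. By Lemma~\ref{lem:root} and Proposition~\ref{prop:thomsplit}, there is a retraction $\widehat F \aquot{n} x \to \widehat F/x$. The composite
  \[
    F \aquot{n} x \to \widehat F \aquot{n} x \to \widehat F/x \simeq \widehat{F/x}
  \]
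  extends the completion map of $F/x$, and Lemma~\ref{lem:homogeneous} applies.
\end{proof}

\section{Operations}\label{sec:operations}

We now show that the range of Theorem~\ref{thm:exponent} is optimal.

\begin{reminder}\label{rem:HL}
  An integer $N$ determines a map of $\E_{n+1}$-algebras
  \[
    \Free_{\E_{n+1}}(S^0) \simeq \bigoplus_m \Sigma^\infty_+B_m(\R^{n+1}) \to \SS.
  \]
  Its $m$th component is the restriction of the total power operation $P_m(N)$, a class in $\pi^0((B\Sigma_m)_+)$. For $N \geq 0$, this is the class of the $\Sigma_m$-set $\{1,\dots,N\}^m$.

  Hill and Lawson \cite[\S 7.3]{HillLawson} show that if $A$ is an $\E_n$-ring in which $N=0$, then the composite $\Free_{\E_{n+1}}(S^0) \to \SS \to A$ factors through the augmentation. Thus $P_m(N)$ vanishes in the $A$-cohomology of $B_m(\R^{n+1})$ for every $m \geq 1$.
\end{reminder}

Let $L$ be the skeleton of dimension $(p-1)r_p(k)$ in the standard cell structure on $BC_p$. Write $\lambda \in \widetilde\pi^0(L)$ for the class of the virtual $C_p$-set $[C_p]-p$.

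\begin{lemma}\label{lem:nonzero}
  The class $p^{k-1}\lambda$ is nonzero.
\end{lemma}

\begin{proof}
  Let $p=2$ and $r = r_2(k)$, so that $L = \RP^r$. Write $\sigma$ for the sign representation. Landweber's theorem \cite{Landweber}, reproved in \cite{GuillouIsaksen}, says that for $j \geq 1$ there is a stable $C_2$-map $S^{j\sigma} \to S^0$ whose degree on fixed points is an odd multiple of $2^k$ if and only if $j \leq r_2(k)$. The cofiber sequence $S((r+1)\sigma)_+ \to S^0 \to S^{(r+1)\sigma}$ gives an exact sequence
  \[
    [S^{(r+1)\sigma},S^0]^{C_2} \to [S^0,S^0]^{C_2} \to \pi^0(\RP^r_+).
  \]
  The element $2^{k-1}([C_2]-2)$ has degree $-2^k$ on fixed points. It is not in the image of the first map, even $2$-locally, and so its image $2^{k-1}\lambda$ is nonzero.

  Let $p$ be odd and $j = k(p-1)$, so that $L$ has dimension $2j$. The lens space $S^{2j+1}/C_p$ is obtained from $L$ by attaching one odd cell. Its $K$-theory
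  \[
    K^0(S^{2j+1}/C_p) \cong \Z[\chi]/\bigl(\chi^p-1,\ (1-\chi)^{j+1}\bigr)
  \]
  therefore injects into $K^0(L)$. The image of $\lambda$ in $K$-theory is $1+\chi+\dots+\chi^{p-1}-p$. Sending $\chi$ to a primitive $p$th root of unity $\omega$ takes $p^{k-1}\lambda$ to $-p^k \in \Z[\omega]/(1-\omega)^{j+1}$. This is nonzero, because $p^k$ is a unit multiple of $(1-\omega)^j$.
\end{proof}

\begin{proposition}\label{prop:sharp}
  If $n \geq r_p(k)$, then the unit of an $\E_n$-ring $A$ cannot extend to a split monomorphism $\SS/p^k \to A$.
\end{proposition}

\begin{proof}
  By forgetting structure we may assume that $n = r_p(k)$. We claim that the stable map $L \to B\Sigma_p$ factors through $B_p(\R^{n+1})$. For $p=2$ this is clear, since $B_2(\R^{n+1}) \simeq \RP^n = L$. For odd $p$, F.~Cohen's calculation \cite[\S III.5]{CLM} shows that $B_p(\R^{2k+1}) \to B\Sigma_p$ is an isomorphism on mod $p$ homology through degree $2k(p-1)$. Its stable cofiber is thus $p$-locally $2k(p-1)$-connected, and the claim follows because $L$ has dimension $2k(p-1)$.

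  Let $N = p^k$, and suppose that the unit extends to a split monomorphism $\SS/N \to A$. Then $N=0$ in $A$, so $P_p(N)$ vanishes in the reduced $A$-cohomology of $L$ by Reminder~\ref{rem:HL}. The $C_p$-set $\{1,\dots,N\}^p$ has $N$ fixed points and $c = (N^p-N)/p$ free orbits, so that
  \[
    P_p(N)|_L = N^p + c\lambda.
  \]
  Hence $c\lambda$ maps to zero in $A$, and therefore in its retract $\SS/N$. This means that $c\lambda$ is divisible by $p^k$ in $\widetilde\pi^0(L)$. That group is killed by $p^k$ by Lemma~\ref{lem:cohomotopy}(2), so $c\lambda = 0$. But $c$ is a $p$-local unit multiple of $p^{k-1}$, which contradicts Lemma~\ref{lem:nonzero}.
\end{proof}

\begin{theorem}\label{thm:main}
  For a prime $p$ and integers $n,k \geq 1$, the following are equivalent.
  \begin{enumerate}
  \item $n < r_p(k)$.
  \item The class $p^{k-1}\zeta_n$ is zero in the $p$-local stable cohomotopy of $W_n$.
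  \item There is an equivalence $\SS \aquot{n} p^k \simeq \SS/p^k \wedge (W_n)_+$ of spectra under $\SS/p^k$.
  \item For every $p$-local $\E_\infty$-ring $R$ and every $x \in p^k\pi_0R$, the map $R/x \to R \aquot{n} x$ has an $R$-linear retraction.
  \item There is an $\E_n$-ring $A$ whose unit extends to a split monomorphism of spectra $\SS/p^k \to A$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Theorem~\ref{thm:exponent} shows that (1) implies (2). Propositions~\ref{prop:sphere} and \ref{prop:universal} show that (2) implies (3) and (4). Each of these implies (5), with $A = \SS \aquot{n} p^k$. Finally, (5) implies (1) by Proposition~\ref{prop:sharp}.
\end{proof}

\section{Special cases}\label{sec:cases}

\begin{example}
  The largest $n$ for which $\SS/2^k$ splits off $\SS \aquot{n} 2^k$ is given below, where $n=0$ refers to the cofiber itself.
  \[
    \begin{array}{c|cccccccc}
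      2^k & 2 & 4 & 8 & 16 & 32 & 64 & 128 & 256 \\ \hline
      n   & 0 & 1 & 2 & 6  & 8  & 9  & 10  & 14
    \end{array}
  \]
  For instance, $\SS/16$ is a unital retract of an $\E_6$-ring, but it admits no $\E_7$-structure.
\end{example}

\begin{example}
  For $n=2$, the only prime powers for which the splitting fails are the primes themselves and $4$. For every other prime power,
  \[
    \SS \aquot{2} p^k \simeq \SS/p^k \wedge \Omega^2(S^3\langle 3\rangle)_+.
  \]
\end{example}

\begin{example}
  The equivalence of (1) and (2) determines the $p$-local order of $\zeta_n$. For odd $p$ it is $p^{\lfloor n/2\rfloor}$. For $p=2$ it is $2^{k-1}$, where $k$ is the least integer with $n < r_2(k)$. For $n = 1,\dots,8$ this gives the orders $2,4,8,8,8,8,16,16$.
\end{example}

\section{Applications}\label{sec:applications}

\subsection{Power operations}

\begin{corollary}\label{cor:operations}
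  If $n < r_p(k)$, then for every $m$ the restriction of $P_m(p^k)$ to $B_m(\R^{n+1})$ is the constant $p^{km}$ in $p$-local stable cohomotopy.
\end{corollary}

\begin{proof}
  Let $R = \SS[\![y]\!]$ be the completion of the monoid algebra $\SS[\mathbb N]$, and let $u = 1+p^ky$. As in the proof of Proposition~\ref{prop:universal}, $u$ is a $p^{k-1}$th power, so $u_*\zeta_n$ is null.

  Since $u$ is a unit, the restriction of $P_m(u)$ to $B_m(\R^{n+1})$ is the composite
  \[
    B_m(\R^{n+1}) \to \Omega^{n+1}_mS^{n+1} \to QS^0 \xrightarrow{\Omega u_*} \GL_1R,
  \]
  where the first map is group completion and the subscript denotes the component of degree $m$. Translation identifies this component with $\Omega W_n$, and identifies the remaining composite with $u^m \cdot \Omega(u_*\zeta_n)$. Therefore $P_m(u) = u^m$ in $\pi^0(B_m(\R^{n+1})_+)[\![y]\!]$.

  On the other hand, $P_i(y) = y^i$ because $y$ comes from a commutative monoid. The sum formula \cite[\S II.1]{BMMS} then gives
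  \[
    P_m(1+p^ky) = \sum_{i=0}^m \tr_{\Sigma_i \times \Sigma_{m-i}}^{\Sigma_m}\bigl(P_i(p^k)\bigr)\, y^i.
  \]
  Comparing the coefficients of $y^m$ proves the result.
\end{proof}

\begin{remark}
  By Reminder~\ref{rem:HL}, an $\E_n$-structure on $\SS/p^k$ forces all of these operations to vanish modulo $p^k$. Corollary~\ref{cor:operations} shows that this condition is satisfied in every arity when $n < r_p(k)$. Any further obstruction to an $\E_n$-structure must therefore come from something other than the values of these operations.
\end{remark}

\subsection{Hurewicz kernels and nilpotence}

\begin{corollary}
  Let $R$ be a $p$-local $\E_\infty$-ring, $x \in p^k\pi_0R$, and $n < r_p(k)$. For every $R$-module $M$, the kernel of
  \[
    \pi_*M \to \pi_*\bigl(M \otimes_R (R \aquot{n} x)\bigr)
  \]
  is exactly $x\pi_*M$.
\end{corollary}

\begin{proof}
  By Theorem~\ref{thm:main}(4), it agrees with the kernel of $\pi_*M \to \pi_*(M/x)$.
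\end{proof}

\begin{corollary}\label{cor:bousfield}
  If $n < r_2(k)$, then $A = \SS \aquot{n} 2^k$ is an $\E_n$-ring of characteristic $2^k$ with the Bousfield class of $\SS/2$. For every finite $h \geq 1$, the unit of the $\E_n$-ring $L_{K(h)}A$ is a non-nilpotent class which is killed by $2^k$ and has trivial integral Hurewicz image.
\end{corollary}

\begin{proof}
  By Theorem~\ref{thm:main}(3), $A$ is the smash product of $\SS/2^k$ with a spectrum having $\SS$ as a summand. This gives the first statement, and shows that $L_{K(h)}A$ is nonzero. Since $L_{K(h)}A$ is $E(h)$-local, and $E(h)$-localization is smashing and takes $H\Z$ to $H\mathbb Q$, its integral homology is rational. This homology is also killed by $2^k$, so it vanishes.
\end{proof}

\end{document}
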